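\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Shat}{\check{\mathcal S}}
\newcommand{\hU}{\widehat U}
\newcommand{\oM}{\overline M}
\newcommand{\la}{\mathrm{la}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\JL}{\mathrm{JL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
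\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Finite length over the Lie algebra]{Finite length over the Lie algebra for $p$-adic representations of the quaternion algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the quaternion division algebra over $\Q_p$. We apply Scholze's functor to an arbitrary admissible unitary Banach space representation of $\GL_2(\Q_p)$ of finite length, and prove that the locally analytic vectors of the result have finite length already under the Lie algebra of $D^\times$. Under the hypotheses of Liu and Wang, $\JL(\rho)^{\la}$ has at most four infinite dimensional constituents under the Lie algebra, and this bound is attained. The main tool is a coadmissibility theorem valid for every central division algebra over a $p$-adic field.
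\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and finite extensions $F$ and $E$ of $\Q_p$. The field $E$ is the field of coefficients; we write $\cO$, $\varpi$ and $\F$ for its ring of integers, a uniformizer and its residue field. Let $D$ be a central division algebra over $F$, and let $\fg$ be the Lie algebra of the $\Q_p$-analytic group $D^\times$. When $D$ has invariant $1/n$, Scholze \cite{Sch} uses the Lubin--Tate tower to define functors $\mathcal S^i$ from admissible smooth $\cO$-torsion representations of $\GL_n(F)$ to those of $D^\times$. By passing to the limit, Pa\v{s}k\=unas \cite{Pas} attaches to each admissible unitary Banach space representation $\Pi$ of $\GL_n(F)$ admissible unitary Banach space representations $\Shat^i(\Pi)$ of $D^\times$, with a commuting Galois action.

Take $n=2$ and $F=\Q_p$, and let $\Pi(\rho)$ correspond to an absolutely irreducible $\rho\colon G_{\Q_p}\to\GL_2(E)$ under the $p$-adic local Langlands correspondence. The finite length of $\Shat^1(\Pi(\rho))$ was proved by Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS} under a condition on the Hodge--Tate--Sen weights, and by Hu and Wang \cite{HW} for generic $\rho$ of global origin. Liu and Wang \cite[Theorem 1.1]{LW} prove it under the following hypothesis:
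\begin{itemize}
\item[(G)] $p\ge5$, and either $\overline\rho$ is a twist of $\Ind_{G_{\Q_{p^2}}}^{G_{\Q_p}}\omega_2^{r+1}$ with $2\le r\le p-3$, or $\overline\rho^{\rm ss}\cong\chi_1\oplus\chi_2$ with $\chi_1\chi_2^{-1}$ ramified.
\end{itemize}
They also show that $\Shat^1(\Pi(\rho))\cong\rho\boxtimes\JL(\rho)$ for a representation $\JL(\rho)$ of $D^\times$. More recently, Ding \cite{Ding} has proved finite length, also for the locally analytic vectors, for all admissible Banach space representations of $D^\times$ with an infinitesimal character, when $n=2$ and either $p>2$ or $F=\Q_p$. For generic $\overline\rho$, Xiao \cite{Xiao} shows that the $D^\times$-representation $\JL(\rho)^{\la}$ is irreducible modulo a finite dimensional subspace.

These statements concern $D^\times$ or a fixed open subgroup, and do not bound the length as the subgroup shrinks. For $\GL_2(\Q_p)$ there is no such bound: in a principal series, the functions supported in any compact open subset of $\mathbb P^1(\Q_p)$ form a subspace stable under an open subgroup. Our main result is that for $D^\times$ the length remains finite even if one forgets the group and keeps only the Lie algebra.

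\begin{theorem}\label{thm1}
Let $n=2$ and let $\Pi$ be an admissible unitary Banach space representation of $\GL_2(F)$. Suppose that
\begin{enumerate}
\item $F=\Q_p$ and $\Pi$ is topologically of finite length, or
\item $p>2$ and $\Pi^{\la}$ has an infinitesimal character.
\end{enumerate}
Let $i\ge0$ and $V=\Shat^i(\Pi)$. Then $V^{\la}$ is topologically of finite length as a $\fg$-module, and some open subgroup of $D^\times$ preserves all closed $\fg$-stable subspaces of $V^{\la}$. In particular, the length of $V|_K$ is bounded independently of the open subgroup $K\subset D^\times$.
\end{theorem}

Case (1) covers $\Pi(\rho)$ for every $p$ and every $\rho$. Under (G) we can be much more precise. Let $D^{\times,1}$ be the kernel of the reduced norm.

\begin{theorem}\label{thm2}
Let $\rho\colon G_{\Q_p}\to\GL_2(E)$ be continuous and absolutely irreducible, and assume {\rm(G)}. Then $\JL(\rho)$ has exactly one infinite dimensional Jordan--H\"older factor $J(\rho)$. Let $t$ be the number of characters $\chi$ of $\Q_p^\times$ with $J(\rho)\otimes(\chi\circ\Nrd)\cong J(\rho)$. Then $t\in\{1,2,4\}$ and, after a finite extension of $E$,
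\[
J(\rho)|_{D^{\times,1}}=J_1\oplus\dots\oplus J_t,
\]
where the $J_i^{\la}$ are topologically irreducible and pairwise non-isomorphic as $\fg$-modules. The number $t$ is at least the number of $\chi$ with $\rho\otimes\chi\cong\rho$, and $t=4$ occurs for every $p\ge5$.
\end{theorem}

Both theorems rest on a result with no restriction on $p$, $F$ or $D$. Let $\hU$ be the Arens--Michael envelope of $U(\fg)$, that is, the algebra of everywhere convergent power series in a basis of $\fg$. We call a Banach space representation $V$ \emph{$Z(\fg)$-finite} if $V^{\la}$ is killed by an ideal of finite codimension in the center $Z(\fg)$ of $U(\fg)$.

\begin{theorem}\label{thm3}
Let $D$ be any central division algebra over $F$, let $K\subset D^\times$ be an open subgroup, and let $V$ be a $Z(\fg)$-finite admissible Banach space representation of $K$.
\begin{enumerate}
\item The strong dual of $V^{\la}$ is a coadmissible $\hU$-module.
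\item Every topologically irreducible subquotient of the $K$-representation $V^{\la}$ is a finite direct sum of topologically irreducible $\fg$-modules.
\item If $V^{\la}$ has finite length under $K$, then it has finite length under $\fg$, and some open subgroup preserves all its closed $\fg$-stable subspaces.
\item The $U(\fg)$-finite vectors of $V^{\la}$, and in particular the locally algebraic vectors, form a finite dimensional space.
\end{enumerate}
\end{theorem}

This applies to $\Shat^i(\Pi)$ for every $n$ and $F$, as soon as $\Pi^{\la}$ has an infinitesimal character. So (4) extends \cite[Theorem 1.5]{LW} to $\GL_n(F)$.

\begin{remark}
For $n\ge3$, and for $n=p=2$ with $F\ne\Q_2$, we show that finite length under the group and under the Lie algebra are equivalent, but we do not prove either. In Theorem \ref{thm2}, hypothesis (G) is used only to quote a multiplicity computed in \cite{LW}. We do not determine $t$ in terms of $\rho$ in general.
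\end{remark}

Here is the idea of the proofs. The algebra $\hU$ cannot distinguish a representation from its twists by smooth characters. So Theorem \ref{thm3}(1) amounts to saying that, for a small congruence subgroup $H_m$ and a character $\psi\neq1$ of $H_m$ of order $p$, the twist $V\otimes\psi$ has no nonzero $H_m$-analytic vector. We show that such a vector would produce a nonzero $\F_p$-rational point on the characteristic variety of $V$ modulo $\varpi$. On the other hand, the norm form of $D$ gives an element of $Z(\fg)$, whose symbol vanishes on this variety by a method of Sorgdrager \cite{Sor}. Since $D$ is a division algebra, the norm form has no nontrivial rational zero. For Theorem \ref{thm2} we choose a filtration for which the characteristic variety consists of four curves, permuted simply transitively by $D^\times/\Q_p^\times D^{\times,1}$. A further splitting on a small subgroup would force $p$ to divide a multiplicity which is at most $4$.

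The necessary facts on distribution algebras and on Scholze's functor are collected in \S\ref{dist} and \S\ref{scholze}. Theorem \ref{thm3} is proved in \S\ref{lie}. The quaternion algebra over $\Q_p$ is studied in \S\ref{quat}, and Theorems \ref{thm1} and \ref{thm2} are deduced in \S\ref{main}.

\subsection{Notation}
The valuations of $E$ and $D$ are denoted by $v$, with $v(p)=1$. We write $\sigma(x)$ for the principal symbol of an element of a filtered module. Thus $\gr E=\F[\sigma(\varpi)^{\pm1}]$, and we put $\pi=\sigma(p)$. Enveloping algebras have coefficients in $E$, and locally analytic means locally $\Q_p$-analytic. Length, irreducibility and subquotients always refer to closed subspaces, and homomorphisms are continuous. Duals carry the contragredient action. We write $\omega_2\colon G_{\Q_{p^2}}\to\F_{p^2}^\times$ for the character giving the action on $(-p)^{1/(p^2-1)}$.

By \emph{Schur's lemma} we mean the following results of \cite{DS}. An irreducible admissible Banach space or locally analytic representation of a $p$-adic Lie group has a finite dimensional endomorphism algebra, which is $E$ if the representation is absolutely irreducible. It becomes a finite direct sum of absolutely irreducible representations over a finite extension of $E$.

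\section{Distribution algebras}\label{dist}

\subsection{Valuations}
Let $H$ be a compact $p$-adic Lie group with a $p$-valuation $\nu$ in the sense of \cite{Laz}. We assume that $\nu$ takes rational values and that
\begin{equation}\label{abelian}
\nu([g,h])>\nu(g)+\nu(h)\qquad(g,h\ne1).
\end{equation}
Let $g_1,\dots,g_d$ be an ordered basis. Put $\nu_i=\nu(g_i)$, $b_i=g_i-1$, $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$ and $\nu\alpha=\sum\nu_i\alpha_i$. The algebra $\Lambda(H)=\cO[\![H]\!][1/p]$ consists of the series $\sum c_\alpha b^\alpha$ with bounded coefficients. For rational $s\in(0,1]$, let $\Lambda_s(H)$ be its completion for
\[
v_s\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\,\big(v(c_\alpha)+s\,\nu\alpha\big).
\]

\begin{lemma}\label{val}
The function $v_s$ is a multiplicative valuation, independent of the ordered basis, and $v_s(g-1)\ge s\nu(g)$ for $g\in H$. We have $\gr\Lambda_s(H)=(\gr E)[x_1,\dots,x_d]$ with $x_i=\sigma(b_i)$.
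\end{lemma}
\begin{proof}
By Lazard's theorem (\cite[III.2.3]{Laz}, \cite[\S28]{Schn}), $v_1$ is a ring filtration on $\Z_p[\![H]\!]$ with $v_1(g-1)=\nu(g)$, and its graded ring is the enveloping algebra of $\gr H$. This ring is commutative by \eqref{abelian}. On $\Z_p[\![H]\!]$ we have $v_s\ge sv_1$. Hence
\[
v_s(b^\alpha b^\beta-b^{\alpha+\beta})>s(\nu\alpha+\nu\beta),\qquad v_s(g-1)\ge s\nu(g).
\]
The first inequality gives multiplicativity and the graded ring. The second then shows that the valuations defined by two ordered bases dominate each other.
\end{proof}

In particular, automorphisms of $(H,\nu)$ act isometrically on $\Lambda_s(H)$, and $g\mapsto g-1$ induces additive maps $\gr^wH\to\gr^{sw}\Lambda_s(H)$. In the same way, giving $b^\alpha$ the degree $\nu\alpha$ defines a filtration of $\F[\![H]\!]$ with graded ring $\F[x_1,\dots,x_d]$.

All these rings are complete, with noetherian graded rings. A filtration on a module is \emph{good} if it is the quotient filtration from a finite free module whose basis vectors have rational degrees. Good filtrations are complete and separated, and induce good filtrations on subquotients. The support of the graded module and its multiplicities along the components of the support do not depend on the good filtration, and the multiplicities are additive. See \cite{LvO} and \cite[Appendix D]{HTT}.

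\subsection{The characteristic variety}
Let $V$ be an admissible Banach space representation of $H$. Its dual $M$ is a finitely generated $\Lambda(H)$-module. Put $M_s=\Lambda_s(H)\otimes_{\Lambda(H)}M$, and let $\cD(H)=\varprojlim_s\Lambda_s(H)$ be the distribution algebra. By \cite[Theorem 7.1]{ST}, the functor $V\mapsto V^{\la}$ is exact, $V^{\la}$ is dense in $V$, and the strong dual of $V^{\la}$ is
\[
\cM=\cD(H)\otimes_{\Lambda(H)}M=\varprojlim_sM_s.
\]
(The $\Lambda_s(H)$ are cofinal with the Banach algebras used in \cite{ST}.) The image of $\cM$ in $M_s$ is dense. Since $V^{\la}$ is reflexive, orthogonality matches its closed subspaces with those of $\cM$, and we shall work with $\cM$.

Choose a finitely generated $\cO[\![H]\!]$-lattice $M^\circ\subset M$ and put $\oM=M^\circ/\varpi$. Choose generators $m_j$ of $M^\circ$ and rational numbers $\delta_j$. Giving $m_j$ the degree $\delta_j$ defines a good filtration on $\oM$, and giving it the degree $s\delta_j$ defines one on $M_s$. Let $\Ch(M)\subset\overline\F{}^d$ be the support of $\gr\oM$. The next lemma is a form of the comparison in \cite[\S5]{Sor}; we include a proof.

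\begin{lemma}\label{compare}
For all small $s$ there is an isomorphism of $\gr\Lambda_s(H)$-modules
\[
\gr M_s\cong\gr E\otimes_\F\gr\oM
\]
matching the classes of the $m_j$. For such $s$, if $\Delta\in\cD(H)$ kills $\cM$, then the symbol of $\Delta$ in $(\gr E)[x_1,\dots,x_d]$ vanishes at every point of $\Ch(M)$.
\end{lemma}
\begin{proof}
Extend the given surjection onto $\oM$ to an exact sequence $\overline L_2\to\overline L_1\to\overline L_0\to\oM\to0$, with $\overline L_i$ finite filtered free, whose graded sequence is exact. As $M^\circ$ is $\cO$-flat, it lifts to an exact sequence $L_2\to L_1\to L_0\to M^\circ\to0$ with $L_i$ free over $\cO[\![H]\!]$.

Suppose that the reduction of $\lambda\in\cO[\![H]\!]$ has degree at least $c$, and that $sc<v(\varpi)$. Then $v_s(\lambda)\ge sc$, and the class of $\lambda$ in degree $sc$ is the class of its reduction in degree $c$. Apply this to the finitely many matrix entries of $L_\bullet$. For small $s$ we find that $\Lambda_s(H)\otimes L_\bullet$, with the degrees of the basis vectors multiplied by $s$, is a filtered complex with graded complex $\gr E\otimes\gr\overline L_\bullet$. The latter is exact in the middle. Hence the map $\Lambda_s(H)\otimes L_1\to\Lambda_s(H)\otimes L_0$ is strict, and its cokernel has the stated graded module. Finally, $\Delta$ kills $M_s$ by density, so its symbol kills $\gr E\otimes\gr\oM$.
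\end{proof}

\subsection{One-parameter subgroups}
Restriction to a suitable commutative subgroup is also a basic tool in \cite{Ding}. We need the following version.

\begin{lemma}\label{torus}
Let $g$ belong to an ordered basis of $H$, and put $T=g^{\Z_p}$ and $x=\sigma(g-1)$. Suppose that $x$ has no zero on $\Ch(M)\setminus\{0\}$.
\begin{enumerate}
\item $M$ is finitely generated over $\Lambda(T)$, we have $M_s=\Lambda_s(T)\otimes_{\Lambda(T)}M$ for small $s$, and $\cM=\cD(T)\otimes_{\Lambda(T)}M$.
\item Let $\cN\subset\cM$ be closed and $T$-stable, and let $\cN_s$ be the closure of its image in $M_s$. For small $s$ we have $\cN_s=\Lambda_s(T)\otimes_{\cD(T)}\cN$. The rank $\rk_g\cN$ of this $\Lambda_s(T)$-module does not depend on $s$, and is the rank of $\gr\cN_s$ over $(\gr E)[x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The hypothesis says that $\gr\oM$ is finitely generated over $\F[x]$. To prove (1) we may choose the $m_j$ so that their classes generate it over $\F[x]$. Then they generate $M^\circ$ over $\cO[\![T]\!]$, and define the same filtration on $\oM$ for $T$ and for $H$. By Lemma \ref{compare} for both groups, the map $\Lambda_s(T)\otimes M\to M_s$ is bijective on graded modules, hence bijective. This gives (1).

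So $\cM$ is a coadmissible $\cD(T)$-module, that is, a coherent sheaf on the open unit disc. Then $\cN$ is a coherent subsheaf \cite[\S3]{ST}, and $\cN_s$ is its module of sections on a closed disc. The filtration of $M_s$, and hence that of $\cN_s$, is good over $\Lambda_s(T)$. This gives (2).
\end{proof}

\section{Scholze's functor}\label{scholze}

In this section $D$ has invariant $1/n$, and $\Pi$ is an admissible unitary Banach space representation of $\GL_n(F)$. We use the following known results.

\begin{theorem}\label{known}
\hfill
\begin{enumerate}
\item The $\Shat^i$ form a cohomological $\delta$-functor.
\item If $\Pi$ has a central character, then so does $\Shat^i(\Pi)$. For a unitary character $\chi$ of $F^\times$ we have $\Shat^i(\Pi\otimes\chi\circ\det)\cong\Shat^i(\Pi)\otimes\chi\circ\Nrd$ as $D^\times$-representations.
\item If $\Pi^{\la}$ has an infinitesimal character, then so does $\Shat^i(\Pi)^{\la}$.
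\item Let $n=2$, $F=\Q_p$, and let $\rho$ be as in Theorem \ref{thm2}. Then $\Shat^1(\Pi(\rho))\cong\rho\boxtimes\JL(\rho)$, and $\JL(\rho)$ has multiplicity $4$ in the sense of Hu and Wang (recalled in Remark \ref{HWmult}).
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), invert $p$ in the long exact sequence attached to an exact sequence of dual lattices; see \cite[\S3]{Pas} and \cite[Proposition 3.2]{LW}. Part (2) is \cite[Lemmas 7.3 and 7.4]{DPS}. Part (3) is a theorem of Dospinescu and Rodr\'iguez Camargo \cite{DRC}; the case of $\Shat^1(\Pi(\rho))$ with $p>2$ is \cite[Theorem 1.1]{DPS}. Part (4) is \cite[Corollary 4.20 and the proof of Theorem 6.4]{LW}.
\end{proof}

\begin{corollary}\label{Zfinite}
Under the hypotheses of Theorem \ref{thm1}, $\Shat^i(\Pi)$ is $Z(\fg)$-finite.
\end{corollary}
\begin{proof}
Only case (1) needs an argument. The property passes to subquotients and extensions, and can be checked after enlarging $E$. By Schur's lemma and Theorem \ref{known}(1), we may thus assume that $\Pi$ is absolutely irreducible. Then $\Pi^{\la}$ has an infinitesimal character (compare \cite{Dos}). Indeed, $\Pi$ is residually of finite length \cite{CDP}, so it is the universal unitary completion of $\Pi^{\la}$ \cite{CD}. The endomorphisms of $\Pi^{\la}$ therefore extend to $\Pi$, and are scalars. Now apply Theorem \ref{known}(3).
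\end{proof}

\section{The action of the Lie algebra}\label{lie}

Throughout this section $D$, $K$ and $V$ are as in Theorem \ref{thm3}. We identify $\fg$ with $D$, and put $d=\dim_{\Q_p}D$.

\subsection{Congruence subgroups}
Write $v(D^\times)=\frac1e\Z$. Choose an integer $a\ge2$ with $H:=1+p^a\cO_D\subset K$, and a rational number $\nu_0$ with $\frac1{p-1}<\nu_0<\frac1{p-1}+\frac1e$. Then
\[
\nu(g)=v(g-1)-a+\nu_0
\]
is a $p$-valuation on $H$, invariant under conjugation by $D^\times$. It satisfies \eqref{abelian} because $\nu_0<a$. Let $\varpi_D$ be a uniformizer of $D$. Let $\partial_1,\dots,\partial_d\in\fg$ be the elements $p^a\theta\varpi_D^j$, where $0\le j<e$ and $\theta$ runs over lifts of an $\F_p$-basis of the residue field of $D$. This basis is orthogonal: $v(\sum c_i\partial_i)=\min v(c_i\partial_i)$ for $c_i\in\Q_p$. The $g_i=\exp\partial_i$ form an ordered basis of $H$, and
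\begin{equation}\label{window}
\frac1{p-1}<\nu_i<\frac p{p-1}.
\end{equation}
We give $H_m=1+p^{a+m}\cO_D$ the $p$-valuation $\nu-m$. Its ordered basis $(g_i^{p^m})$ again has valuations $\nu_i$. Put $U_m=\Lambda_1(H_m)$. The following is standard; see for instance \cite[Proposition 2.1]{Ding}.

\begin{lemma}\label{crossed}
Let $r\in(0,1]$ be rational and $s=rp^{-m}$. Then $\Lambda_r(H_m)$ embeds isometrically in $\Lambda_s(H)$, with $\sigma(g_i^{p^m}-1)=x_i^{p^m}$, and
\[
M_s=\Lambda_r(H_m)\otimes_{\Lambda(H_m)}M.
\]
For $r=1$ we also have $\sigma(p^m\partial_i)=x_i^{p^m}$, and the monomials $(p^m\partial)^\alpha$ form an orthogonal basis of $U_m$.
\end{lemma}
\begin{proof}
Since $r\nu_i<\frac p{p-1}$, the unique dominant term of $(1+b_i)^{p^m}-1$ is $b_i^{p^m}$. This gives the embedding, and shows that the $b^\alpha$ with all $\alpha_i<p^m$ form a basis of $\Lambda_s(H)$ over $\Lambda_r(H_m)$. They also form a basis of $\Lambda(H)$ over $\Lambda(H_m)$, whence the formula for $M_s$. Since $\nu_i>\frac1{p-1}$, the unique dominant term of $p^m\partial_i=\log g_i^{p^m}$ in $U_m$ is $g_i^{p^m}-1$.
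\end{proof}

Thus $\hU=\varprojlim U_m$. After a finite extension of $E$, the algebra $U_m$ is the affinoid enveloping algebra of $p^m\mathcal L$ for a fixed Lie lattice $\mathcal L\subset E\otimes\fg$. So the maps $U_{m+1}\to U_m$ are flat for large $m$, and they present $\hU$ as a Fr\'echet--Stein algebra \cite[\S6]{AW}.

\subsection{The norm form}
\begin{proposition}\label{elliptic}
Let $w\in\{\nu_1,\dots,\nu_d\}$. There is a polynomial $Q_w\in\F_p[x_1,\dots,x_d]$, involving only monomials $x^\alpha$ with $|\alpha|=d$ and $\nu\alpha=dw$, such that
\begin{enumerate}
\item $Q_w(\xi)\ne0$ for every nonzero $\xi\in\F_p^d$ supported on $\{i:\nu_i=w\}$;
\item $Q_w$ vanishes on $\Ch(M)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $y\in D$, let $\Tr y$ and $\det y$ be the trace and the determinant of left multiplication by $y$ on the $\Q_p$-vector space $D$. We have $v(\det y)=d\,v(y)$. Identify $\fg^*$ with $D$ by the invariant pairing $\Tr(yz)$, and let $(y_i)$ be the basis dual to $(\partial_i)$. The substitution $z\mapsto y^{-1}z$ shows that the dual valuation $\inf_{z\ne0}(v(\Tr yz)-v(z))$ differs from $v(y)$ by a constant. So $(y_i)$ is orthogonal for $v$, and $v(y_i)=c-\nu_i$ for a constant $c$.

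Write $\det(\sum x_iy_i)=\sum_{|\alpha|=d}q_\alpha x^\alpha$. In the basis $(\partial_i)$, the $(j,k)$ entry of multiplication by $y$ has valuation at least $v(y)+\nu_k-\nu_j$. Expanding the determinant gives $v(q_\alpha)\ge dc-\nu\alpha$. For rational $u$ with $d(c-u)\in\Z$, let $Q_u$ be the reduction modulo $p$ of
\[
p^{-d(c-u)}\sum_{\nu\alpha=du}q_\alpha x^\alpha.
\]
If $\tilde\xi\in\Z^d$ lifts a vector $\xi$ as in (1) and has the same support, then $y=\sum\tilde\xi_iy_i$ has valuation $c-w$. So $v(\det y)=d(c-w)$, which proves (1).

The element $\sum q_\alpha\partial^\alpha$ of the symmetric algebra of $\fg$ is the invariant function $\det$ on $\fg^*$. Its symmetrization $\Delta$ lies in $Z(\fg)$, and differs from the ordered expression $\sum q_\alpha\partial^\alpha$ by terms of degree less than $d$. Since $V$ is $Z(\fg)$-finite, $R(\Delta)$ kills $\cM$ for some monic polynomial $R$ of degree $l\ge1$. Take $s=p^{-m}$. By Lemma \ref{crossed}, the element $p^{md}\sum q_\alpha\partial^\alpha$ of $\Lambda_s(H)$ has valuation $dc$, while $p^{md}$ times a fixed element of degree less than $d$ has valuation tending to infinity with $m$. So for large $m$ the symbol of $p^{mdl}R(\Delta)$ is
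\[
\Big(\sum_u\pi^{d(c-u)}Q_u(x)^{p^m}\Big)^l.
\]
It vanishes on $\Ch(M)$ by Lemma \ref{compare}. As the powers of $\pi$ are linearly independent over $\overline\F$, each $Q_u$ vanishes there.
\end{proof}

\subsection{Coadmissibility}
Assume for the moment that $E$ contains a primitive $p$-th root of unity $\zeta$. The group $H_m/H_{m+1}$ is an $\F_p$-vector space with basis $(g_i^{p^m})$. For a character $\psi$ of this group, let $\iota_\psi\colon\Lambda(H_m)\to U_m$ be the homomorphism $h\mapsto\psi(h)h$.

\begin{proposition}\label{vanish}
For all large $m$ and all $\psi\ne1$ we have $U_m\otimes_{\iota_\psi,\Lambda(H_m)}M=0$.
\end{proposition}
\begin{proof}
Take $m$ such that Lemma \ref{compare} holds for all $s\le p^{-m}$. Write $\psi(g_i^{p^m})=\zeta^{a_i}$ with $a_i\in\F_p$, and put
\[
w=\max\{\nu_i:a_i\ne0\},\qquad r=\frac1{(p-1)w}<1,\qquad s=rp^{-m}.
\]
Define $\xi\in\F_p^d\setminus\{0\}$ by $\xi_i=a_i$ if $\nu_i=w$, and $\xi_i=0$ otherwise. Let $B_i=g_i^{p^m}-1$. In $U_m$, the element
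\[
\iota_\psi(B_i)=(\zeta^{a_i}-1)+\zeta^{a_i}B_i
\]
has valuation $\frac1{p-1}=rw$ if $a_i\ne0$, and $\nu_i$ if $a_i=0$. So its valuation is at least $r\nu_i$, with equality exactly when $\xi_i\ne0$. Hence $\iota_\psi$ extends to a filtered homomorphism $\Lambda_r(H_m)\to U_m$, which sends $\sigma(B_i)$ to $\xi_i\,\sigma(\zeta-1)$ on graded rings. By Lemma \ref{crossed}, we must show that $U_m\otimes_{\iota_\psi,\Lambda_r(H_m)}M_s=0$.

By Proposition \ref{elliptic}(2) and Lemma \ref{compare}, some power $Q_w^l$ kills $\gr M_s$. Choose $f\in\Lambda_r(H_m)$ with symbol
\[
Q_w(\sigma(B_1),\dots,\sigma(B_d))^l=Q_w(x)^{lp^m}.
\]
This symbol is mapped to $Q_w(\xi)^l\sigma(\zeta-1)^{dl}$, which is a unit of $\gr E$ by Proposition \ref{elliptic}(1). So $\iota_\psi(f)$ is a unit of $U_m$, of valuation $v_r(f)$.

Choose finitely many $n_j\in M_s$, of degrees $\epsilon_j$, whose symbols generate $\gr M_s$ over $\gr\Lambda_r(H_m)$. Since $\sigma(f)$ kills $\gr M_s$, we can write $fn_j=\sum_k\lambda_{jk}n_k$ with $\lambda_{jk}\in\Lambda_r(H_m)$ and $v_r(\lambda_{jk})+\epsilon_k>v_r(f)+\epsilon_j$. In the tensor product this gives
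\[
1\otimes n_j=\sum_ku_{jk}\otimes n_k,\qquad u_{jk}=\iota_\psi(f)^{-1}\iota_\psi(\lambda_{jk}),
\]
where $u_{jk}$ has valuation greater than $\epsilon_j-\epsilon_k$. The matrix $(u_{jk})$ is topologically nilpotent, so $1-(u_{jk})$ is invertible. Therefore the generators $1\otimes n_j$ all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
By Lemma \ref{crossed}, $\cM$ is the topological inverse limit of the finitely generated $U_m$-modules
\[
\cM^{(m)}:=M_{p^{-m}}=U_m\otimes_{\Lambda(H_m)}M.
\]
We must show that $U_m\otimes_{U_{m+1}}\cM^{(m+1)}\to\cM^{(m)}$ is bijective for large $m$. For this we may assume $\zeta\in E$. The map
\[
U_m\otimes_{\Lambda(H_{m+1})}\Lambda(H_m)\longrightarrow\bigoplus_\psi U_m,\qquad u\otimes\lambda\longmapsto(u\,\iota_\psi(\lambda))_\psi
\]
is an isomorphism of bimodules, because the character table of $H_m/H_{m+1}$ is invertible. Hence
\[
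U_m\otimes_{U_{m+1}}\cM^{(m+1)}=U_m\otimes_{\Lambda(H_{m+1})}M=\bigoplus_\psi U_m\otimes_{\iota_\psi,\Lambda(H_m)}M.
\]
Our map is the projection onto the summand $\psi=1$. The other summands vanish by Proposition \ref{vanish}.
\end{proof}

\subsection{A finiteness criterion}
From now on $m$ is always taken large enough for the above to apply. We use the following facts from \cite[\S3]{ST}. Coadmissible $\hU$-modules form an abelian category, in which the subobjects are the closed submodules, that is, the closed $\fg$-stable subspaces. The functor $\cN\mapsto\cN^{(m)}:=U_m\otimes_{\hU}\cN$ is exact, the image of $\cN$ in $\cN^{(m)}$ is dense, and $\cN\mapsto(\cN^{(m)})_m$ is an equivalence with systems of finitely generated modules compatible under base change.

If $\cN$ is a $K$-stable subquotient of $\cM$, then $K$ acts on $\cN^{(m)}$ by $k(u\otimes n)=kuk^{-1}\otimes kn$. The subgroup $H_m$ acts through its inclusion in $U_m$, since it does so on $\cM^{(m)}$. So every $U_m$-submodule of $\cN^{(m)}$ is stable under $H_m$.

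\begin{proof}[Proof of Theorem \ref{thm3}(2)]
Let $\cN$ be a subquotient of $\cM$ which is irreducible under $K$. For an $H_m$-stable subspace $X$ of $\cN$ or of $\cN^{(m)}$, put $X^\flat=\bigcap_{k\in K}kX$. We claim that finitely many $k$, independent of $X$, suffice in this intersection. This is clear if $K$ is compact. Otherwise $K$ contains a central element $\gamma=p^N$ with $N\ge1$, and $H_m\gamma^\Z$ has finite index in $K$. By Schur's lemma $\gamma$ is algebraic on $\cN$, say of degree $l$. Then $\bigcap_{j\in\Z}\gamma^jX=\bigcap_{0\le j<l}\gamma^{-j}X$, and the claim follows.

Let $\cX\subsetneq\cN$ be a closed $\fg$-stable subspace. By the claim and flatness, the modules $(\cX^{(m)})^\flat$ are compatible under base change. They define a closed $K$-stable subspace of $\cX$, which must be zero. So $(\cX^{(m)})^\flat=0$ for all $m$.

Now fix $m$ with $\cN^{(m)}\ne0$. We have just shown that $\cX^{(m)}\ne\cN^{(m)}$ for every proper $\cX$. Since $U_m$ is noetherian, we can choose a proper $\cX$ for which $\cX^{(m)}$ is maximal. Replace $\cX$ by the preimage of $\cX^{(m)}$ in $\cN$; this does not change $\cX^{(m)}$. Then $\cX$ is a maximal proper closed $\fg$-stable subspace, and it is stable under $H_m$. As $\cX^\flat=0$, the module $\cN$ embeds in a finite direct sum of the simple objects $\cN/k\cX$. So it is semisimple of finite length.
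\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(3)]
By (2), the $\hU$-module $\cM$ has finite length. Choose $m$ such that $\cN^{(m)}\ne0$ for each of its Jordan--H\"older factors $\cN$. Then $\cN^{(m)}\ne0$ for every nonzero subquotient. Let $\cX\subset\cM$ be closed and $\fg$-stable, and let $\cX'$ be the preimage of $\cX^{(m)}$. We have $(\cX'/\cX)^{(m)}=0$, so $\cX=\cX'$. This subspace is stable under $H_m$.
\end{proof}

Let $I\subset Z(\fg)$ be an ideal of finite codimension which kills $\cM$.

\begin{lemma}\label{ideal}
There are a two-sided ideal $\fa\subset U(\fg)$ of finite codimension and an integer $m_1$ with the following properties.
\begin{enumerate}
\item Every finite dimensional $U(\fg)$-module killed by $I$ is killed by $\fa$.
\item A coadmissible $\hU$-module $\cN$ killed by $\fa$ is finite dimensional, and $\cN=\cN^{(m)}$ for $m\ge m_1$.
\end{enumerate}
\end{lemma}
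\begin{proof}
Write $\fg=\mathfrak z\oplus\fg'$ with $\mathfrak z$ central and $\fg'$ semisimple. A module as in (1) is semisimple over $\fg'$. Only finitely many simple $\fg'$-modules can occur, since a finite dimensional simple module is determined by its infinitesimal character. Let $\fa$ be generated by their common annihilator in $U(\fg')$ and by $I\cap U(\mathfrak z)$. This gives (1).

For large $m$ the map $U(\fg)\to U(\fg)/\fa$ extends continuously to $U_m$. The left ideal $U_m\fa$ is closed, because $U_m$ is a noetherian Banach algebra. Since $U(\fg)$ is dense in $U_m$, we get $U_m/U_m\fa=U(\fg)/\fa$. So in (2) the $\cN^{(m)}$ are finitely generated over $U(\fg)/\fa$, and the transition maps are bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(4)]
The dual of a finite dimensional $\fg$-stable subspace of $V^{\la}$ is a quotient of $\cM/\overline{\fa\cM}$, which is finite dimensional by Lemma \ref{ideal}.
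\end{proof}

\section{The quaternion algebra over $\Q_p$}\label{quat}

In this section $D$ is the quaternion division algebra over $\Q_p$, with $\varpi_D^2=p$, and $V$ is a $Z(\fg)$-finite admissible Banach space representation of $D^\times$.

\subsection{Finite length}
For the action of $D^\times$, the following is the case $F=\Q_p$ of \cite[Theorem 1.1]{Ding}. The results of \S\ref{lie} give a short independent proof.

\begin{proposition}\label{Qp}
For every $p$, the $\fg$-module $V^{\la}$ has finite length, and some open subgroup preserves all its closed $\fg$-stable subspaces.
\end{proposition}
\begin{proof}
We keep the notation of \S\ref{lie}, with $(\partial_i)=p^a(1,\theta,\varpi_D,\theta\varpi_D)$. By Theorem \ref{thm3}(3), it suffices to show that $\cM$ has finite length under $H$.

A nonzero polynomial in the central element $\partial_1$ kills $\cM$. So $x_1$ vanishes on $\Ch(M)$, by Lemmas \ref{compare} and \ref{crossed}. Since $\nu_1=\nu_2<\nu_3=\nu_4$, the form $Q_{\nu_1}$ involves only $x_1,x_2$, and $Q_{\nu_3}$ involves only $x_3,x_4$. By Proposition \ref{elliptic}, a point of $\Ch(M)$ with $x_3=0$ therefore has $x_2=x_4=0$. So Lemma \ref{torus} applies to $g_3$, and each $H$-stable subquotient $\cN$ of $\cM$ has a finite rank, additive in exact sequences.

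If the rank of $\cN$ is zero, then all $\cN^{(m)}$ are finite dimensional. So $\fa$ kills $\cN$, and $\cN=\cN^{(m)}$ for $m\ge m_1$. If the rank is positive, then $\cN^{(m)}\ne0$ whenever Lemma \ref{torus} applies to $s=p^{-m}$. Hence there is one $m$ with $\cN^{(m)}\ne0$ for all $\cN\ne0$. As $\cM^{(m)}$ is noetherian, ascending chains of closed $H$-stable subspaces stabilize.

In a descending chain $(\cN_j)$ the rank is constant for $j\ge j_0$. Then all these $\cN_j$ contain $\overline{\fa\cN_{j_0}}$, which has finite codimension in $\cN_{j_0}$ by Lemma \ref{ideal}. So descending chains stabilize too.
\end{proof}

\subsection{Four curves}
For the rest of the section we assume that $p\ge5$, that $\F_{p^2}\subset\F$, and that $V$ has a central character. Let $P=D^{\times,1}\cap(1+\varpi_D\cO_D)$. Since $1+\varpi_D\cO_D=P\times(1+p\Z_p)$, the restriction $V|_P$ is admissible and has the same locally analytic vectors as $V$. We now apply \S\ref{dist} to $P$, with a new valuation and a new basis.

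Choose a rational $w$ with $\frac1{p-1}<w<\frac2{p+1}$, and put $w'=\frac{p+1}2w$. Then $2w<w'<1$. For $g\in P$ and $k\in\Z_{\ge0}$ put
\[
\nu(g)=\begin{cases}w+k&\text{if }v(g-1)=\frac12+k,\\ w'+k&\text{if }v(g-1)=1+k.\end{cases}
\]
We have $v(g^p-1)=v(g-1)+1$ and $v([g,h]-1)\ge v(g-1)+v(h-1)$. With $2w<w'<1$, this shows that $\nu$ is a $p$-valuation satisfying \eqref{abelian}. It is invariant under conjugation by $D^\times$.

Choose $\delta\in D$ such that $\delta\varpi_D=-\varpi_D\delta$ and $\delta^2=u\in\Z_p^\times$ is not a square. Put
\[
\partial_1=\varpi_D,\qquad\partial_2=\delta\varpi_D,\qquad\partial_3=p\delta.
\]
The $g_i=\exp\partial_i$ form an ordered basis of $P$, with valuations $w,w,w'$.

\begin{proposition}\label{curves}
The variety $\Ch(M)$ is contained in the union of the four curves
\[
C_{\epsilon,\epsilon'}:\qquad x_2=\epsilon\sqrt u\,x_1,\qquad x_3=2\epsilon'\sqrt{-u}\,x_1^{(p+1)/2}\qquad(\epsilon,\epsilon'=\pm1).
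\]
Conjugation induces a simply transitive action of $D^\times/\Q_p^\times D^{\times,1}$ on these curves.
\end{proposition}
\begin{proof}
We have $[\partial_1,\partial_2]=-2\partial_3$, $[\partial_3,\partial_1]=2p\partial_2$ and $[\partial_3,\partial_2]=2pu\partial_1$. So the element $\Omega=u\partial_1^2-\partial_2^2+p^{-1}\partial_3^2$ of $U(\fg)$ is central. Take $s=1/((p-1)p^mw)$ and write $X_i=x_i^{p^m}$. In $\partial_i=\log(1+b_i)$, the dominant terms for $v_s$ are those of exponents $p^m$ and $p^{m+1}$ if $i=1,2$, and that of exponent $p^m$ if $i=3$. Hence $p^{2m}\Omega$ has valuation $\frac2{p-1}$ and symbol
\[
S=u(X_1+\pi^{-1}X_1^p)^2-(X_2+\pi^{-1}X_2^p)^2+\pi^{-1}X_3^2.
\]
For some monic polynomial $R$ of degree $l\ge1$, the element $R(\Omega)$ kills $\cM$. For large $m$ the symbol of $p^{2ml}R(\Omega)$ is $S^l$, so $S$ vanishes on $\Ch(M)$. The coefficients of $\pi^0$ and $\pi^{-1}$ give the equations
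\[
x_2^2=ux_1^2,\qquad x_3^2=2x_2^{p+1}-2ux_1^{p+1}.
\]
Since $u^{(p+1)/2}=-u$ in $\F_p$, the second becomes $x_3^2=-4ux_1^{p+1}$. This proves the first assertion.

The group $1+\varpi_D\cO_D$ acts trivially on the $x_i$. Conjugation by $\varpi_D$ sends $(x_1,x_2,x_3)$ to $(x_1,-x_2,-x_3)$, so it changes both signs $\epsilon,\epsilon'$. Let $\theta\in\Q_p(\delta)$ be a root of unity of order $p^2-1$. It fixes $x_3$, and $x_2\pm\sqrt u\,x_1$ are eigenvectors for it, with eigenvalues $\lambda^{\pm1}$ of order $p+1$. As $\lambda^{(p+1)/2}=-1$, it preserves $\epsilon$ and changes $\epsilon'$. These elements generate $D^\times$, which therefore acts through a simply transitive abelian group of order $4$. The kernel contains the center and the commutator subgroup $D^{\times,1}$, whose product has index $4$.
\end{proof}

Let $g\in P$ with $\nu(g)=w$. The symbol of $g-1$ is a nonzero $\F_p$-linear combination of $x_1$ and $x_2$. Since $\sqrt u\notin\F_p$, it maps each of the four curves isomorphically onto the affine line. So Lemma \ref{torus} applies to $g$. In particular $\cN\mapsto\cN_s$ is an exact functor on $P$-stable subquotients of $\cM$, for small $s$. For each of the curves $C$, let $m_C(\cN)$ be the length of $\gr\cN_s$ at the prime ideal of $\gr\Lambda_s(P)$ generated by the equations of $C$. We suppress $s$ from the notation; everything below holds for each small $s$. The $m_C$ are additive, and
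\begin{equation}\label{mult}
\rk_g\cN=\sum_Cm_C(\cN),\qquad m_{\gamma C}(\gamma\cN)=m_C(\cN)\quad(\gamma\in D^\times).
\end{equation}
Thus the rank of a $D^\times$-stable subquotient is divisible by $4$. Put $T=g_1^{\Z_p}$, and let $\mu(V)=\rk_{g_1}\cM$ be the rank of $M$ over $\Lambda(T)$.

\begin{remark}\label{HWmult}
This agrees with the multiplicity of \cite{HW}, as recalled in \cite[\S5.1]{LW}. There one filters $\F[\![P]\!]$ by the powers of its maximal ideal. The degree one part has a basis $y,z$ of eigenvectors for $\F_{p^2}^\times$, the graded module of $\oM$ is a successive extension of finitely generated $\F[y,z]/(yz)$-modules, and one adds up their lengths at the two minimal primes. The class of $g_1-1$ is $c_1y+c_2z$ with $c_1c_2\ne0$, as it is not an eigenvector. So this sum is the rank of the graded module over $\F[c_1y+c_2z]$, which is the rank of $\oM$ over $\F[\![T]\!]$. This equals $\mu(V)$, because $M^\circ$ is $\cO$-flat.
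\end{remark}

\subsection{Representations of multiplicity four}
\begin{theorem}\label{four}
Suppose that $\mu(V)=4$. Then $V$ has exactly one infinite dimensional Jordan--H\"older factor $J$. The number $t$ of characters $\chi$ with $J\otimes(\chi\circ\Nrd)\cong J$ divides $4$. After a finite extension of $E$ we have $J|_{D^{\times,1}}=J_1\oplus\dots\oplus J_t$, where the $J_i^{\la}$ are irreducible and pairwise non-isomorphic $\fg$-modules.
\end{theorem}
\begin{proof}
By Proposition \ref{Qp}, $V$ has finite length. Each factor has multiplicity divisible by $4$, and multiplicity zero means finite dimension. This gives the first assertion. Over a finite extension of $E$, the representation $J$ has no nonzero finite dimensional subquotient, so it stays irreducible by the same count. We now assume $V=J$. By \eqref{mult}, $m_C(\cM)=1$ for all four curves $C$.

\emph{Step 1: $M$ is free over $\Lambda(T)$, and $\cM$ is irreducible under $D^\times$.} (Compare \cite{Xiao}, where irreducibility is proved by another method.) Since $\Lambda(T)$ is a principal ideal domain, $\cM\cong M_{\rm tor}\oplus\cD(T)^4$, where the torsion part $M_{\rm tor}$ is finite dimensional. So $M_{\rm tor}$ is the space of $T$-finite vectors of $\cM$. It is $\fg$-stable, because $\fg\otimes\cM\to\cM$ is $T$-equivariant. By Proposition \ref{Qp} it is stable under an open subgroup, so its $D^\times$-translates span a finite dimensional subspace of $M$. As $J$ is irreducible, $M_{\rm tor}=0$.

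Hence every nonzero closed $T$-stable subspace $\cN\subset\cM$ has positive rank. If $\cN$ is $D^\times$-stable, its rank is $4$. Then $M_s/\cN_s$ is finite dimensional, and its dual is a subrepresentation of $J$. So $M_s=\cN_s$ for all small $s$, and $\cN=\cM$.

\emph{Step 2: restriction to $P$.} By Proposition \ref{Qp}, $\cM$ has a minimal nonzero closed $P$-stable subspace. Its translates span $\cM$, so $\cM=\cN_1\oplus\dots\oplus\cN_{t'}$ with each $\cN_i$ irreducible under $P$. The sets
\[
\Sigma_i=\{C:m_C(\cN_i)=1\}
\]
are nonempty and partition the four curves. So the $\cN_i$ are pairwise non-isomorphic, and $D^\times$ permutes them as it permutes the $\Sigma_i$. By Proposition \ref{curves}, they are stable under $D^{\times,1}$ and are permuted transitively. Hence $t'$ divides $4$. Enlarge $E$ so that $t'$ is maximal. Then the $\cN_i$ are absolutely irreducible under $P$.

\emph{Step 3: each $\cN=\cN_i$ is absolutely irreducible under every open subgroup of $P$.} Suppose not, and let $K$ be maximal among the open normal subgroups of $P$ for which this fails. Then $K\ne P$, so there is a normal subgroup $K'\supset K$ with $[K':K]=p$. Enlarge $E$ so that it contains the $p$-th roots of unity and $\cN|_K$ is reducible. As in Step 2, $\cN|_K$ is semisimple. So $B=\End_K(\cN)$ is larger than $\End_{K'}(\cN)=E$.

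Let $\phi\in B$ be a nonzero eigenvector for a nontrivial character of $K'/K$. Its kernel and image are $K'$-stable, so it is invertible. It follows that $B=\bigoplus_{j=0}^{p-1}E\phi^j$ with $\phi^p\in E^\times$. After enlarging $E$ again, $B\cong E^p$, and $K'$ permutes the $p$ primitive idempotents cyclically. The whole group $P$ acts on $B$ and permutes these idempotents. So
\[
\cN=\bigoplus_{h\in P/P'}h\cX,
\]
where $P'$ has index $p$, hence is normal, and $\cX$ is closed and $P'$-stable.

The subgroup $\{g:\nu(g)>w\}$ has index $p^2$ in $P$, so $P'$ contains an element $g$ with $\nu(g)=w$. For $h\in P$, the elements $g-1$ and $h^{-1}gh-1$ have the same symbol. By Lemma \ref{torus}(2),
\[
\rk_g(h\cX)=\rk_{h^{-1}gh}\cX=\rk_g\cX.
\]
Thus $p$ divides $\rk_g\cN$. But $1\le\rk_g\cN\le4$ by \eqref{mult}, a contradiction.

\emph{Step 4: the $\fg$-modules $\cN_i$.} They are irreducible by Step 3 and Proposition \ref{Qp}. Suppose that $\cN_i\cong\cN_j$ as $\fg$-modules, with $i\ne j$. The graph of an isomorphism is a closed $\fg$-stable subspace of $\cM$, so it is stable under an open normal subgroup $K$ of $P$. By Step 3 and Schur's lemma, $\Hom_K(\cN_i,\cN_j)$ is a line. Hence $\cN_j\cong\cN_i\otimes\psi$ as $P$-representations, for a character $\psi$ of $p$-power order. As $\psi\equiv1\pmod\varpi$, for small $s$ the map $g\mapsto\psi(g)g$ extends to an automorphism of $\Lambda_s(P)$ which induces the identity on the graded ring. So $\Sigma_i=\Sigma_j$, a contradiction.

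\emph{Step 5: the projections onto the $\cN_i$ preserve $M$.} Choose $e_1,\dots,e_4\in M^\circ$ whose reductions have symbols linearly independent over $\F[x_1]$, of degrees $\delta_1,\dots,\delta_4$. Include them among the generators in Lemma \ref{compare}, and write $v_s$ for the resulting degree function on $M_s$. For small $s$, the $\sigma(e_k)$ are a basis of a free $(\gr E)[x_1]$-submodule $L\subset\gr M_s$. So
\begin{equation}\label{orth}
v_s\Big(\sum f_ke_k\Big)=\min_k\,(v_s(f_k)+s\delta_k)\qquad(f_k\in\Lambda_s(T)),
\end{equation}
and the symbol of such a sum lies in $L$. Choose $0\ne f\in\Lambda(T)$ with $fM\subset\bigoplus\Lambda(T)e_k$.

Let $n\in M$, and write $n=\sum n_i$ with $n_i\in\cN_i$. We claim that $v_s(fn_i)\ge v_s(fn)$ for all $i$. If not, the symbols of those $fn_i$ which have minimal degree add up to zero. Then, for some $i$, the module
\[
\gr\cN_{i,s}\cap\gr\Big(\bigoplus_{j\ne i}\cN_{j,s}\Big)
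\]
contains a nonzero element of $L$. But this module has multiplicity zero along each of the four curves, so it is torsion over $(\gr E)[x_1]$. This contradiction proves the claim.

Write $fn_i=\sum f_{ik}e_k$ with $f_{ik}\in\cD(T)$. By the claim and \eqref{orth}, $v_s(f_{ik})$ is bounded below as $s\to0$. This means that $f_{ik}\in\Lambda(T)$, so $fn_i\in M$. By Weierstrass division $\Lambda(T)/f=\cD(T)/f$, so $f\cM\cap M=fM$. As $\cM$ is free over $\cD(T)$, we get $n_i\in M$.

By Step 5, $J|_{D^{\times,1}}=J_1\oplus\dots\oplus J_{t'}$ with $J_i^{\la}$ dual to $\cN_i$. So $\End_{D^{\times,1}}(J)=E^{t'}$ is a transitive permutation representation of the abelian group $D^\times/\Q_p^\times D^{\times,1}$, and is the sum of $t'$ distinct characters. The character $\chi\circ\Nrd$ occurs in it exactly when $J\otimes(\chi\circ\Nrd)\cong J$. Hence $t'=t$.
\end{proof}

\section{Main result}\label{main}

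\begin{proof}[Proof of Theorem \ref{thm1}]
By Corollary \ref{Zfinite}, $V$ is $Z(\fg)$-finite. In case (1) we apply Proposition \ref{Qp}.

In case (2), $V^{\la}$ has an infinitesimal character by Theorem \ref{known}(3). Ding's theorem \cite[Theorem 1.1]{Ding} states that, for $p>2$ and $D$ the quaternion division algebra over $F$, the locally analytic vectors of an admissible Banach space representation of $D^\times$ have finite length under $D^\times$ if they have an infinitesimal character. So Theorem \ref{thm3}(3) applies with $K=D^\times$.

Finally, a closed subspace $W\subset V$ stable under an open subgroup is the closure of $W^{\la}$, which is a closed $\fg$-stable subspace of $V^{\la}$. So for every open $K$, the length of $V|_K$ is at most the length of the $\fg$-module $V^{\la}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{known}, Corollary \ref{Zfinite} and Remark \ref{HWmult}, Theorem \ref{four} applies to $V=\JL(\rho)$. It remains to prove the last sentence.

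Suppose that $\rho\otimes\chi\cong\rho$. Then $\Pi(\rho)\otimes(\chi\circ\det)\cong\Pi(\rho)$. By Theorem \ref{known}(2), $\JL(\rho)^{\oplus2}$ is isomorphic to its twist by $\chi\circ\Nrd$, and hence so is $J(\rho)$. This gives the lower bound for $t$.

Let $\eta$ be the Teichm\"uller lift of $\omega_2^{(p+1)/2}$, and let $\rho=\Ind_{G_{\Q_{p^2}}}^{G_{\Q_p}}\eta$. It satisfies (G), with $r=(p-1)/2$. The conjugate of $\eta$ is $\eta^p$, and $\eta^{p-1}$ is the restriction of the quadratic character attached to $\Q_p(\sqrt{-p})$. So $\rho$ is invariant under twisting by this character, and also by the unramified quadratic character. Hence $t=4$.
\end{proof}

\begin{remark}
Let $p\ge5$, and let $\Pi$ be a unitary principal series as in \cite[Theorem 1.2]{LW}. Then $\Shat^1(\Pi)$ has multiplicity $4$ by \cite[Lemma 5.1 and Corollary 6.2]{LW}. So Theorem \ref{four} applies to it as well.
\end{remark}

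\begin{remark}
When $t=4$, each $J_i$ has multiplicity one as a representation of $P$. Hu and Wang show that multiplicity one is impossible for representations of $\cO_D^\times$, and indeed the $J_i$ are not stable under $\cO_D^\times$. The example shows that their result does not extend to $1+\varpi_D\cO_D$, contrary to a parenthetical remark in the introduction of the preprint \cite{HW}.
\end{remark}

\end{document}
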